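\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\emd}{\mathsf{EMD}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\polylog}{polylog}

\title{Interactive Lower Bounds for the Planar Earth Mover's Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alice and Bob each hold a multiset of points in the grid $[\Delta]^2$, and they want to estimate the Earth Mover's Distance (EMD) between the two multisets within a factor of $1\pm\eps$. We show that every randomized protocol for this task exchanges $(\log\Delta)^{\Omega(\log(1/\eps))}$ bits, regardless of the number of rounds. Consequently, planar EMD has no streaming approximation scheme with $f(\eps)\polylog\Delta$ space for any function $f$, even if the stream has only insertions and the algorithm may make $f(\eps)\polylog\Delta$ passes. This answers in the negative the question of whether EMD, like the minimum spanning tree, can be $(1\pm\eps)$-approximated in space polynomial in $\log\Delta$ and $1/\eps$.
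\end{abstract}

\section{Introduction}

Geometric data often arrive as a long stream or are divided among several machines, so that no algorithm can hold all the points at once. One then asks which quantities can be estimated from a small amount of information about the input. For points in a grid $[\Delta]^2$, the usual goal is a $(1\pm\eps)$-approximation using a number of bits polynomial in $\log\Delta$ and $1/\eps$. This goal has been reached, for example, for the weight of the Euclidean minimum spanning tree~\cite{FIS}.

\medskip
We study the \emph{two-party communication model}. Alice and Bob each know one part of the input. They share random bits, have unlimited computing power, and may talk for any number of rounds. Only the total number of bits exchanged is counted. Sketches and multi-pass streaming algorithms can be simulated in this model, so a lower bound here applies to both.

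\medskip
Our problem is the \emph{Earth Mover's Distance}. For multisets $A$ and $B$ of the same size, it is defined as
\[
\emd(A,B)=\min_{\pi:A\to B}\ \sum_{a\in A}\|a-\pi(a)\|,
\]
where $\pi$ is a bijection and $\|\cdot\|$ is the $\ell_1$-norm or the $\ell_2$-norm. Alice holds $A$ and Bob holds $B$. On a line, $\emd$ is the $\ell_1$-distance between two vectors of prefix sums, so it can be $(1\pm\eps)$-approximated with an $\ell_1$-sketch~\cite{Indyk06}. In the plane, the space needed to approximate $\emd$ has been an open problem since Indyk raised it in 2006; see~\cite[Problems 7 and 49]{Open}. Andoni, Nikolov, Onak and Yaroslavtsev~\cite{ANOY} single out the $(1+\eps)$ version of the question.

\begin{table}[ht]
\centering
\begin{tabular}{lllll}
\toprule
 & Approximation & Bits & Model & Reference\\
\midrule
UB & $O(\log\Delta)$ & $\polylog\Delta$ & one pass & \cite{Charikar,Indyk04}\\
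UB & $O(1/\delta)$ & $\Delta^{\delta}\polylog\Delta$ & one pass & \cite{ADIW}\\
\midrule
LB & $O(1)$ & $\omega(1)$ & interactive & \cite{AKR}\\
LB & $1\pm\eps$ & $\Omega(1/\eps^2)$ & interactive & via \cite{CR}\\
LB & $1\pm\eps$ & $(\log\Delta)^{\Omega(\log(1/\eps))}$ & interactive & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Upper bounds (UB) and lower bounds (LB) for $\emd$ between multisets of $\Delta^{O(1)}$ points in $[\Delta]^2$.}
\label{tab:results}
\end{table}

\paragraph{Our results.}
We prove that the exponent of $\log\Delta$ must grow as $\eps$ decreases. Table~\ref{tab:results} compares this with earlier bounds.

\begin{theorem}\label{thm:main}
There are constants $c,\eps_0>0$ and $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$ and $2^{-\log^{1/3}\Delta}\le\eps\le\eps_0$. Consider a randomized protocol that, for all multisets $A,B$ in $[\Delta]^2$ of the same size at most $\Delta$, estimates $\emd(A,B)$ within a factor of $1\pm\eps$ with probability at least $2/3$. Then the protocol uses at least $(\log\Delta)^{c\log(1/\eps)}$ bits. This holds for both the $\ell_1$-norm and the $\ell_2$-norm.
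\end{theorem}

A $p$-pass algorithm with $s$ bits of memory, run on the points of $A$ followed by those of $B$, gives a protocol with at most $2ps$ bits. Hence we obtain the following.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, a $p$-pass algorithm with $s$ bits of memory satisfies $ps\ge\frac12(\log\Delta)^{c\log(1/\eps)}$, even on insertion-only streams.
\end{corollary}

Two ranges of $\eps$ are worth noting.
\begin{itemize}
\item For every constant $C$, there is a constant $\eps>0$ for which $\log^C\Delta$ bits do not suffice. Thus no bound of the form $f(\eps)\polylog\Delta$ is possible.
\item For every $\eps=o(1)$, the communication is superpolylogarithmic. For $\eps=1/\log\Delta$, it is at least $(\log\Delta)^{\Omega(\log\log\Delta)}$.
\end{itemize}
The theorem does not exclude a bound of the form $(\log\Delta)^{g(\eps)}$. In particular, it does not decide whether some constant factor is achievable with $\polylog\Delta$ bits.

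The proof uses a horizontal flow that passes through a region tiled with smaller regions, each of which demands a certain amount of flow. If the demands vary from row to row, the flow can split among the rows, and the average demand is enough. If they vary from column to column, the same flow crosses every column, and the maximum demand is needed. We spread the variation over many scales, so that a few samples cannot reveal its direction. We then nest this construction. Each level of nesting shrinks the gap in $\emd$ by a constant factor, but multiplies the communication by $(\log\Delta)^{\Omega(1)}$.

\paragraph{Related work.}
The $O(\log\Delta)$-approximation comes from embedding $\emd$ into $\ell_1$~\cite{Charikar,Indyk04}. Naor and Schechtman~\cite{NS} showed that every such embedding has distortion $\Omega(\sqrt{\log\Delta})$, and Gartland and Ostrovskii~\cite{GO} improved this to $\Omega(\log\Delta)$. Andoni, Do Ba, Indyk and Woodruff~\cite{ADIW} obtained a constant factor in polynomial space. Yousefi and Ostrovsky~\cite{YO} gave a $(1+\eps)$-approximation for the case that one multiset has few distinct points.

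The work closest to ours is by Andoni, Krauthgamer and Razenshteyn~\cite{AKR}, who ruled out a constant approximation with a constant number of bits. The recent overview in~\cite{PSW} still lists this as the known lower bound in the plane. The Gap-Hamming bound~\cite{CR} gives $\Omega(1/\eps^2)$, and bounds polynomial in the inverse additive error appear in~\cite{Mai}. To our knowledge, no published lower bound is superpolynomial in $\log\Delta$ and $1/\eps$, even for one pass. For $\emd$ in high dimensions, see~\cite{AIK,CJLW}.

Our proof borrows several ideas. Nesting trees whose structure is hidden among many levels is how Zhan, Kimmel and Hassidim~\cite{ZKH} proved a superpolynomial query lower bound for NAND trees. Newman and Varma~\cite{NV} used nested hidden scales for the longest increasing subsequence. The alternating stripes are the laminates of homogenization theory~\cite{Milton}. To pass from queries to communication, we write rectangles as nonnegative combinations of conjunctions, following G\"o\"os, Lovett, Meka, Watson and Zuckerman~\cite{GLMWZ}; see also~\cite{KMR}. These papers encode each hidden bit by logarithmically many input bits. We use a single noisy pair of bits, and prove the version that we need by an induction in the style of hypercontractivity~\cite{ODonnell}.

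\paragraph{Preliminaries.}
We write $[M]=\{1,\dots,M\}$, and $\log$ has base two. We use two standard facts, each valid for both norms.
\begin{itemize}
\item[(F1)] Suppose that a real-valued flow on the edges of the grid has net outflow $A(v)-B(v)$ at every vertex $v$, where $A(v)$ and $B(v)$ are multiplicities. Then $\emd(A,B)$ is at most the sum of the absolute values of the flow.
\item[(F2)] If $|\phi(u)-\phi(v)|\le\kappa\|u-v\|_2$ for all $u,v$, then $\emd(A,B)\ge\frac1\kappa\big(\sum_{b\in B}\phi(b)-\sum_{a\in A}\phi(a)\big)$.
\end{itemize}

A \emph{conjunction} $C$ on $\{\pm1\}^N$ prescribes the values of some coordinates, and its \emph{width} $|C|$ is their number. We write $C(z)=1$ if $z$ has the prescribed values, and $C(z)=0$ otherwise.

The construction has two integer parameters $k\ge1$ and $q$, where $q$ exceeds a sufficiently large constant. We also fix
\[
\eta=\frac{2^{-10k}}{324},\qquad m=\frac{100(k+1)q^2}{\eta},\qquad K=m^4 .
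\]

\section{The light gadget and the heavy gadget}\label{sec:gadgets}

This section defines two distributions of inputs and shows that narrow conjunctions cannot tell them apart. The geometry is postponed to Section~\ref{sec:emd}.

\subsection{The construction}

A gadget has a \emph{level} $j\ge0$ and a \emph{type} $\tau\in\{+1,-1\}$. It is \emph{heavy} if $\tau=+1$ and \emph{light} if $\tau=-1$. It consists of coordinates, each of which has a \emph{label} in $\{\pm1\}$. A level-$0$ gadget of type $\tau$ has $K$ coordinates, all labeled $\tau$.

For $j\ge1$, a level-$j$ gadget of type $\tau$ is built on a complete quadtree of depth $q^2$. We order the children of each node as bottom left, bottom right, top left, top right, and let
\[
\sigma^{-}=(+1,+1,-1,-1),\qquad \sigma^{+}=(+1,-1,+1,-1).
\]
Every node gets an integer \emph{value}, and the root has value $0$. A node of value $w$ draws an independent uniform sign $s$ and gives the value $w+s\sigma^\tau_u$ to its $u$th child. Thus, in a light gadget the two children in a row have the same value, and in a heavy gadget the two children in a column do. Let
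\[
\theta(w)=\frac{\max\{-q,\min\{w,q\}\}}{2q}\in\Big[-\frac12,\frac12\Big].
\]
A leaf of value $w$ holds a \emph{group} of $K$ independent level-$(j-1)$ gadgets, each of which is heavy with probability $(1+\theta(w))/2$. The coordinates of the level-$j$ gadget are those of all gadgets in its groups. We let $P_j^\tau(C)$ be the probability that its labels satisfy a conjunction $C$.

\paragraph{The inputs.}
Let $z\in\{\pm1\}^N$ be the labels of a level-$k$ gadget. Alice gets $X\in\{\pm1\}^N$ and Bob gets $Y\in\{\pm1\}^N$, where
\begin{equation}\label{eq:noise}
\text{given $z$, the pairs $(X_i,Y_i)$ are independent, $\E X_i=\E Y_i=0$, and $\E[X_iY_i]=z_i/9$.}
\end{equation}
Let $\mu^\tau$ be the distribution of this experiment when the level-$k$ gadget has type $\tau$.

An outcome is \emph{typical} if two conditions hold. First, in the group of every leaf of value $w$, at every level, the fraction of heavy gadgets is within $1/m$ of $(1+\theta(w))/2$. Second, in every level-$0$ gadget of type $\tau$, the fraction of coordinates with $X_i=Y_i$ is within $1/m$ of $(1+\tau/9)/2$.

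\begin{lemma}\label{lem:typical}
Under both $\mu^+$ and $\mu^-$, the outcome is typical with probability at least $0.99$.
\end{lemma}
\begin{proof}
There are at most $2(4^{q^2}K)^k$ fractions to consider. By Lemma~\ref{lem:hoeffding}, each of them deviates by more than $1/m$ with probability at most $2e^{-2m^2}$. Since $m\ge100kq^2$, we have $2m^2\ge kq^2\ln4+4k\ln m+6$. The union bound gives a failure probability of at most $4e^{-6}<0.01$.
\end{proof}

\subsection{A lower bound for conjunctions}

\begin{lemma}\label{lem:conj}
For every level $j$ and every conjunction $C$,
\[
|P_j^+(C)-P_j^-(C)|\le |C|\,(2/q)^j\,\big(P_j^+(C)+P_j^-(C)\big).
\]
\end{lemma}
\begin{proof}
We use induction on $j$. For $j=0$, the left side is zero if $|C|=0$, and the bound is trivial otherwise.

Let $j\ge1$. We split $C$ into conjunctions $C_i$, one for each level-$(j-1)$ gadget $i$. If $P^+_{j-1}(C_i)=P^-_{j-1}(C_i)=0$ for some $i$, then both sides are zero. Otherwise, let
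\[
a_i=\frac{P^+_{j-1}(C_i)-P^-_{j-1}(C_i)}{P^+_{j-1}(C_i)+P^-_{j-1}(C_i)},\qquad D=\sum_i|a_i|\le|C|\,(2/q)^{j-1}.
\]
It is enough to show that $|P_j^+(C)-P_j^-(C)|\le(2D/q)(P_j^+(C)+P_j^-(C))$. For this we may assume that $D\le q/2$.

A gadget $i$ at a leaf of value $w$ satisfies $C_i$ with probability $1+\theta(w)a_i$, up to a positive factor that does not depend on $w$. For a node $v$ of the quadtree, let $D_v$ be the sum of $|a_i|$ over the gadgets below $v$. Let $\Phi_v^\tau(w)$ be the expected product of the corresponding terms $1+\theta(\cdot)a_i$, given that $v$ has value $w$. That is, $\Phi_v^\tau(w)=\prod_i(1+\theta(w)a_i)$ for a leaf $v$, and
\begin{equation}\label{eq:rec}
\Phi_v^\tau(w)=\frac12\sum_{s=\pm1}\ \prod_{u}\Phi_u^\tau(w+s\sigma_u^\tau)
\end{equation}
for an inner node $v$ with children $u$. Then $P_j^\tau(C)$ equals $\Phi^\tau_{\mathrm{root}}(0)$, up to a factor that does not depend on $\tau$. We claim that for all $v$, $w$ and $\tau$,
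\[
\text{(a)}\quad\Big|\ln\frac{\Phi_v^\tau(w+1)}{\Phi_v^\tau(w)}\Big|\le\frac{D_v}{q},
\qquad\qquad
\text{(b)}\quad\Big|\ln\frac{\Phi_v^+(w)}{\Phi_v^-(w)}\Big|\le\frac{2D_v^2}{q^2}.
\]

At a leaf, (a) holds because $|\theta(w+1)-\theta(w)|\le1/(2q)$, and $\ln(1+\theta a)$ has derivative at most $2|a|$ in absolute value for $|\theta|\le1/2$ and $|a|\le 1$. It passes from the children to the parent by~\eqref{eq:rec}.

At a leaf, the left side of (b) is zero. For an inner node, we transform the expression for $\Phi_v^+(w)$ into that for $\Phi_v^-(w)$ in two steps. First, we replace every $\Phi_u^+$ by $\Phi_u^-$. By (b) for the children, this changes the logarithm by at most $2\sum_uD_u^2/q^2$.

Second, we replace $\sigma^+$ by $\sigma^-$. Write $\Phi_u^-(w\pm1)=\bar\Phi_u\cdot(1\pm\beta_u)$. By (a), $|\beta_u|\le\tanh(D_u/q)\le D_u/q$. The terms of odd degree cancel when we average over $s$, so the expression with $\sigma^\tau$ equals $\Pi^\tau\prod_u\bar\Phi_u$, where
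\[
\Pi^\tau=1+\sum_{u<u'}\sigma^\tau_u\sigma^\tau_{u'}\beta_u\beta_{u'}+\beta_1\beta_2\beta_3\beta_4 .
\]
Let $S=\sum_{u<u'}D_uD_{u'}/q^2$, and note that $S\le D^2/(2q^2)\le1/8$. We have $\Pi^\pm\ge1-2S\ge3/4$ and $|\Pi^+-\Pi^-|\le2S$. Hence the second step changes the logarithm by at most $4S$. The two changes add up to $2D_v^2/q^2$, which proves (b).

By (b) at the root,
\[
\frac{|P_j^+(C)-P_j^-(C)|}{P_j^+(C)+P_j^-(C)}\le\tanh\frac{D^2}{q^2}\le\frac{D^2}{q^2}\le\frac{2D}{q}.\qedhere
\]
\end{proof}

\section{A lower bound for distinguishing the gadgets}

In this section we extend Lemma~\ref{lem:conj} from conjunctions to protocols. The precise statement is as follows.

\begin{lemma}\label{lem:protocol}
Consider a randomized protocol on $(X,Y)$ with at most $b$ bits of communication, whose output is a bit determined by the transcript and the shared randomness. The probabilities that it outputs $1$ under $\mu^+$ and under $\mu^-$ differ by at most $2(b+3)(2/q)^k+1/8$.
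\end{lemma}

We first show that the probability of a rectangle, as a function of the labels, is a nonnegative combination of conjunctions with little weight on the wide ones. Below, $\E_z$ refers to the distribution~\eqref{eq:noise} for a fixed $z$, and $\|f\|=(\E f^2)^{1/2}$ under the uniform distribution.

\begin{lemma}\label{lem:junta}
For all $f,g:\{\pm1\}^N\to[0,\infty)$, there are numbers $\lambda_C\ge0$ such that
\[
\E_z[f(X)g(Y)]=\sum_C\lambda_C\,C(z)\quad\text{for all $z$,}\qquad\text{and}\qquad\sum_C2^{|C|}\lambda_C\le\|f\|\,\|g\|.
\]
\end{lemma}
\begin{proof}
We use induction on $N$, and the case $N=0$ is trivial. Write $f=f_0+X_1u$ and $g=g_0+Y_1v$, where $f_0,u,g_0,v$ are functions of the last $N-1$ coordinates. Since $f,g\ge0$, we have $|u|\le f_0$ and $|v|\le g_0$. Let $u_+$ and $u_-$ be the positive and negative parts of $u$, and similarly for $v$.

For functions $f',g'$ of the last $N-1$ coordinates, write $\langle f',g'\rangle=\E_z[f'(X)g'(Y)]$. Then $\E_z[f(X)g(Y)]=\langle f_0,g_0\rangle+\frac{z_1}{9}\langle u,v\rangle$. Subtracting $\frac19\langle|u|,|v|\rangle$ from the first term and adding it to the second gives
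\[
\E_z[f(X)g(Y)]=\frac12\sum_{s=\pm1}\Big\langle f_0+\frac s3|u|,\ g_0-\frac s3|v|\Big\rangle+\frac29\sum_{s,t=\pm1}\mathbf 1[z_1=st]\,\langle u_s,v_t\rangle .
\]
All functions on the right are nonnegative, so the induction hypothesis applies to every term. This gives the required representation, and it remains to bound $\sum_C2^{|C|}\lambda_C$.

By the Cauchy--Schwarz inequality over $s$, the first sum contributes at most
\[
\Big(\|f_0\|^2+\tfrac19\|u\|^2\Big)^{1/2}\Big(\|g_0\|^2+\tfrac19\|v\|^2\Big)^{1/2}.
\]
In the second sum, every conjunction gains one coordinate. So this sum contributes at most
\[
2\cdot\tfrac29\big(\|u_+\|+\|u_-\|\big)\big(\|v_+\|+\|v_-\|\big)\le\tfrac89\|u\|\,\|v\| .
\]
By the Cauchy--Schwarz inequality again, the total is at most $(\|f_0\|^2+\|u\|^2)^{1/2}(\|g_0\|^2+\|v\|^2)^{1/2}=\|f\|\,\|g\|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:protocol}]
By averaging over the random bits, it suffices to consider a deterministic protocol. The inputs on which it outputs $1$ form a disjoint union of at most $2^b$ rectangles. We apply Lemma~\ref{lem:junta} to the indicator functions of the two sides of each rectangle, and add the results. This shows that the probability of output $1$ given $z$ is $\sum_C\lambda_CC(z)$, where $\lambda_C\ge0$ and $\sum_C2^{|C|}\lambda_C\le2^b$. Under $\mu^\tau$, this probability is $\sum_C\lambda_CP_k^\tau(C)\le1$.

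The conjunctions of width greater than $b+3$ have total weight at most $1/8$. By Lemma~\ref{lem:conj}, the others contribute to the difference at most
\[
(b+3)(2/q)^k\sum_C\lambda_C\big(P_k^+(C)+P_k^-(C)\big)\le2(b+3)(2/q)^k.\qedhere
\]
\end{proof}

\section{A lower bound for the Earth Mover's Distance}\label{sec:emd}

We now turn $X$ and $Y$ into multisets in the plane whose distance reveals the type of the gadget.

\subsection{Patterns and their demands}

Consider the grid graph on $\{0,\dots,M\}\times[M]$. We identify $(x,y)\in[M]^2$ with the horizontal edge directed from $(x-1,y)$ to $(x,y)$. A \emph{pattern} of size $M$ is a function $F:[M]^2\to[-1,1]$. Informally, $F$ says how much flow each horizontal edge demands. For $\chi:\mathbb Z^2\to\mathbb R$, let
\[
D_1\chi(x,y)=\chi(x,y)-\chi(x-1,y),\qquad D_2\chi(x,y)=\chi(x,y)-\chi(x,y-1).
\]
We use a primal and a dual certificate.
\begin{itemize}
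\item $F$ is \emph{$(r,e)$-feasible} if the grid graph has a circulation whose horizontal part $h$ satisfies $r+h\ge F$ everywhere, and whose vertical part has total absolute value at most $eM^2$.
\item $F$ is \emph{$(r,L)$-blocking} if there is a function $\chi$ that vanishes outside $[M-1]^2$ and satisfies
\[
0\le1+D_1\chi\le L,\qquad|D_2\chi|\le L,\qquad\sum_{[M]^2}(1+D_1\chi)F\ge rM^2 .
\]
\end{itemize}
On every horizontal line, such a $\chi$ satisfies $\sum_{x\in[M]}(1+D_1\chi)=M$. We say that $F$ has \emph{demand} $r$ with \emph{error} $e$ and \emph{load} $L$ if it is $(r+e,e)$-feasible and $(r-e,L)$-blocking. This property persists if we increase $e$ or $L$. It also persists if we replace $r$ by $r'$ and add $|r-r'|$ to the error.

A square \emph{array} of patterns of size $M'$, which we call \emph{tiles}, is again a pattern. If every tile is $(r,e)$-feasible, then so is the array, as we can add the circulations. We can also add the translated functions $\chi$ of the tiles. Each of them vanishes on the left, right and top sides of its tile, so on each tile only its own function contributes to $D_1\chi$ and $D_2\chi$.

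\begin{lemma}[Rows]\label{lem:rows}
Consider an $\ell m\times\ell m$ array in which every tile in row $a$ has demand $r_a\in[0,1]$ with error $e$ and load $L$, where $r_{a+\ell}=r_a$. Then the array has demand $r=(r_1+\dots+r_\ell)/\ell$ with error $e+2/m$ and load $L$.
\end{lemma}
\begin{proof}
The sum of the functions $\chi$ of the tiles shows that the array is $(r-e,L)$-blocking.

For feasibility, we add the circulations of the tiles, and send $r_a-r$ further units along every horizontal line in row $a$. The resulting horizontal part $h$ satisfies $r+e+h\ge F$. The further flow creates imbalances of absolute value at most $1$, and only on the left and right sides of the array. On each side, they sum to zero over each period of $\ell M'$ vertices, and we cancel them by vertical flow of total absolute value at most $(\ell M')^2$ per period. There are two sides and $m$ periods, so this adds at most $2m(\ell M')^2=2M^2/m$, where $M=\ell mM'$.
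\end{proof}

\begin{lemma}[Columns]\label{lem:cols}
Consider a $2m\times2m$ array whose columns alternate between two classes. Let $\alpha_1,\alpha_2\ge0$ satisfy $\alpha_1+\alpha_2=2$, and let $r\le1$ and $L\ge2$. Suppose that for each $i$ with $\alpha_i>0$, every tile of class $i$ is $(r,L/\alpha_i)$-blocking. Then the array is $(r-2/m,L)$-blocking.
\end{lemma}
\begin{proof}
Let $M=2mM'$. Define $\zeta$ on $\{0,\dots,M\}$ by $\zeta(0)=0$ and slope $\alpha_i-1$ on the columns of class $i$. Then $\zeta(M)=0$ and $|\zeta|\le M'$. Define $\omega(y)=\min\{1,\,y/M',\,(M-y)/M'\}$ on the same range, and extend both functions by zero. A tile is \emph{inner} if it is not in the first or last row of tiles. Let
\[
\chi(x,y)=\zeta(x)\,\omega(y)+\sum_T\alpha_{i(T)}\,\chi_T(x,y),
\]
where $T$ ranges over the inner tiles with $\alpha_{i(T)}>0$. Here $i(T)$ is the class of $T$, and $\chi_T$ is its translated certificate.

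On an inner tile $T$ of class $i$, we have $\omega=1$. Hence $1+D_1\chi=\alpha_i(1+D_1\chi_T)\in[0,L]$ and $|D_2\chi|=\alpha_i|D_2\chi_T|\le L$, where both expressions are zero if $\alpha_i=0$. On the other tiles, $1+D_1\chi=1+(\alpha_i-1)\omega\in[0,2]$ and $|D_2\chi|\le1$.

The inner tiles cover a $1-1/m$ fraction of the array, and the $\alpha_i$ have average $1$. So they contribute at least $(1-1/m)rM^2$ to $\sum(1+D_1\chi)F$. Each of the $M/m$ remaining horizontal lines contributes at least $-M$. The total is at least $(r-2/m)M^2$.
\end{proof}

\subsection{The demand of a gadget}

We assign a pattern to every part of the construction of Section~\ref{sec:gadgets}.
\begin{itemize}
\item A coordinate $i$ gets the pattern of size $2m$ given by $F(x,y)=(-1)^x(X_i+Y_i)/2$.
\item A level-$0$ gadget gets a $Km\times Km$ array whose rows cycle through its $K$ coordinates. All tiles in a row are copies of the pattern of one coordinate.
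\item A leaf of a quadtree gets a $Km\times Km$ array whose rows cycle in the same way through the $K$ gadgets of its group.
\item An inner node gets a $2m\times2m$ array, obtained by repeating the $2\times2$ arrangement of its children periodically. A gadget of positive level gets the pattern of its root.
\end{itemize}
This layout does not depend on the types, the values or the labels. Define
\[
\gamma_j=\frac{4^{-j}}9,\qquad r_0^-=\frac49,\qquad r_j^+=r_j^-+\gamma_j,\qquad r_{j+1}^-=\frac{r_j^-+r_j^+}2 .
\]
All $r_j^\pm$ lie in $[4/9,5/9]$, and $r_j^-$ is an integer multiple of $\gamma_j$.

\begin{lemma}\label{lem:demand}
In a typical outcome, every level-$j$ gadget of type $\tau$ has demand $r_j^\tau$ with error $e_j=5(j+1)q^2/m$ and load $L_j=2\cdot8^j$.
\end{lemma}
\begin{proof}
Consider first a coordinate $i$. If $X_i\ne Y_i$, its pattern is zero and has demand $0$. If $X_i=Y_i$, its columns alternate between $1$ and $-1$, so the zero circulation shows that it is $(1,0)$-feasible. It is also $(1-2/m,2)$-blocking. To see this, apply Lemma~\ref{lem:cols} to tiles of size one, with $\alpha=2$ on the columns where $F=1$ and $\alpha=0$ on the others. Thus the coordinate has demand $\mathbf 1[X_i=Y_i]$ with error $2/m$ and load $2$. By Lemma~\ref{lem:rows} and typicality, a level-$0$ gadget of type $\tau$ has demand $(1+\tau/9)/2=r_0^\tau$ with error $5/m$ and load $2$.

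Now let $j\ge1$. By induction, Lemma~\ref{lem:rows} and typicality, a leaf of value $w$ has demand
\[
d(w)=r_j^-+\theta(w)\gamma_{j-1}/2
\]
with error $e'=e_{j-1}+3/m$ and load $L_{j-1}$. Note that $d(w)\le r_j^+$, with equality for $w\ge q$. For a node whose distance to the leaves is $t$, let $S_t$ denote a sum of $t$ independent uniform signs. We treat the two types separately, and use $e'+2q^2/m\le e_j$ in both cases.

\emph{The light gadget.} We claim that such a node of value $w$ has demand $\E\,d(w+S_t)$ with error $e'+2t/m$ and load $L_{j-1}$. Indeed, the rows of its array alternate between children of value $w+1$ and children of value $w-1$, so the claim follows by induction on $t$ from Lemma~\ref{lem:rows} with $\ell=2$. Since $\theta$ is odd, the root has demand $r_j^-$.

\emph{The heavy gadget.} Every leaf is $(r_j^++e',e')$-feasible, and therefore so is the root. Let $p_t(w)=\Pr[w+S_t\ge q]$. We claim that if $p_t(w)>0$, then the node of value $w$ is
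\[
\big(r_j^+-e'-2t/m,\ L_{j-1}/p_t(w)\big)\text{-blocking}.
\]
This holds for $t=0$. For $t\ge1$, the columns of the array alternate between children of value $w+1$ and children of value $w-1$. The numbers $\alpha=p_{t-1}(w\pm1)/p_t(w)$ sum to $2$, so the claim follows from Lemma~\ref{lem:cols}. At the root, $p_{q^2}(0)\ge1/8$ by Lemma~\ref{lem:clt}. Hence the load is at most $8L_{j-1}=L_j$.
\end{proof}

\subsection{Putting it all together}

Let $F$ be the pattern of the level-$k$ gadget, and let $M$ be its size. We abbreviate $r=r_k^-$, $\gamma=\gamma_k$, $L=L_k$ and $e=e_k$. The choice of parameters gives $\eta=\gamma^2/L^2$ and $e=\eta/20$.

By construction, $F=F_X+F_Y$, where $F_X$ depends only on $X$, $F_Y$ depends only on $Y$, and both take values $\pm1/2$. Moreover $\sum F=0$, since this holds for the pattern of each coordinate. Let $\Lambda=2/\gamma$, and consider the following integer flows on the horizontal edges:
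\[
f_X=\Lambda(r-F_X),\qquad f_Y=\Lambda F_Y,\qquad f=f_X-f_Y=\Lambda(r-F).
\]
We write $\partial f(v)$ for the net outflow of a flow $f$ at a vertex $v$. Both $|\partial f_X|$ and $|\partial f_Y|$ are at most $2\Lambda$. Alice forms the multiset $A$ with $2\Lambda+\partial f_X(v)$ copies of every vertex $v$ of the grid graph. Bob forms the multiset $B$ with $2\Lambda+\partial f_Y(v)$ copies. This needs no communication. Both multisets have size $2\Lambda M(M+1)$, and $A(v)-B(v)=\partial f(v)$.

\begin{lemma}\label{lem:gap}
In a typical outcome, $\emd(A,B)\le\Lambda M^2(r+3\eta/20)$ if the level-$k$ gadget is light, and $\emd(A,B)\ge\Lambda M^2(r+9\eta/20)$ if it is heavy.
\end{lemma}
\begin{proof}
Suppose that the gadget is light. By Lemma~\ref{lem:demand}, there is a circulation with $r+h-F\ge-e$ whose vertical part has total absolute value at most $eM^2$. We add $\Lambda$ times this circulation to $f$, which does not change the net outflows. A circulation has no net flow across a vertical cut, so $\sum h=0$. By (F1),
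\[
\emd(A,B)\le\Lambda\sum_{[M]^2}(r+h-F+2e)+\Lambda eM^2=\Lambda M^2(r+3e).
\]

Now suppose that the gadget is heavy, and let $\chi$ certify that $F$ is $(r+\gamma-e,L)$-blocking. Let $\lambda=\gamma/L^2$ and
\[
\phi(x,y)=x-\lambda\big(x+\chi(x,y)\big).
\]
Since $\lambda L\le1$, we have $|D_1\phi|\le1$ and $|D_2\phi|\le\lambda L=\sqrt\eta$. Going first horizontally and then vertically, we get $|\phi(u)-\phi(v)|\le\sqrt{1+\eta}\,\|u-v\|_2$ for all grid points $u,v$. Summation by parts gives
\begin{align*}
\sum_{b\in B}\phi(b)-\sum_{a\in A}\phi(a)&=\sum_{[M]^2}f\,D_1\phi
=\Lambda\sum_{[M]^2}(r-F)-\Lambda\lambda\sum_{[M]^2}(1+D_1\chi)(r-F)\\
&\ge\Lambda M^2\big(r+\lambda(\gamma-e)\big)\ \ge\ \Lambda M^2(r+\eta-e).
\end{align*}
By (F2) and $r+\eta\le1$,
\[
\emd(A,B)\ge\Lambda M^2(r+\eta-e)(1-\eta/2)\ge\Lambda M^2(r+\eta/2-e).
\]
Both bounds now follow from $e=\eta/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
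Let $\eps_0=2^{-44}$, and choose
\[
k=\Big\lfloor\frac{\log(1/\eps)-12}{10}\Big\rfloor,\qquad q=\big\lfloor\log^{1/8}\Delta\big\rfloor .
\]
Then $\frac1{20}\log(1/\eps)\le k\le\log^{1/3}\Delta$ and $\eps\le\eta/10$. The size of the pattern is $M=2m\cdot Km\cdot\big(Km(2m)^{q^2}\big)^k$, and $\log m=O(k+\log q)$. Therefore
\[
\log M=O\big(kq^2(k+\log q)\big)=O(\log^{11/12}\Delta).
\]
For large $\Delta$, the multisets $A$ and $B$ thus have size at most $\Delta$, and they lie in $[\Delta]^2$ after a translation.

Suppose that a protocol with $b$ bits estimates $\emd(A,B)$ within a factor of $1\pm\eps$ with probability at least $2/3$. With one more bit, the player who holds the estimate announces whether it exceeds $\Lambda M^2(r+3\eta/10)$. By Lemma~\ref{lem:gap}, this identifies the type whenever the outcome is typical and the estimate is correct. By Lemma~\ref{lem:typical}, that happens with probability at least $0.66$ under each of $\mu^+$ and $\mu^-$. So the probabilities of a positive answer differ by at least $0.32$, and Lemma~\ref{lem:protocol} gives
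\[
0.32\le2(b+4)(2/q)^k+1/8 .
\]
For large $\Delta$, we conclude that
\[
b\ \ge\ \frac{(q/2)^k}{11}-4\ \ge\ (\log\Delta)^{k/10}\ \ge\ (\log\Delta)^{\log(1/\eps)/200}.\qedhere
\]
\end{proof}

\appendix
\section{Probability bounds}

\begin{lemma}[Hoeffding's inequality~\cite{Hoeffding}]\label{lem:hoeffding}
The average of $K$ independent random variables with values in $[0,1]$ differs from its expectation by more than $\delta$ with probability at most $2e^{-2K\delta^2}$.
\end{lemma}

\begin{lemma}\label{lem:clt}
For all sufficiently large $q$, a sum of $q^2$ independent uniform signs is at least $q$ with probability at least $1/8$.
\end{lemma}
\begin{proof}
By the central limit theorem, this probability tends to the probability that a standard normal variable is at least $1$, which exceeds $0.158$.
\end{proof}

\end{document}
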